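\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title[Surgery, smoothing, and dual complexes]{Surgery, smoothing, and the dual complexes of Calabi--Yau degenerations}
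\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Koll\'ar and Xu, the vertex links in the dual complex of a degeneration of Calabi--Yau threefolds are finite quotients of spheres. We prove that this local condition is the only restriction on a three-dimensional dual complex without boundary, when the components of the central fiber are projective but the family need not be. In particular, every closed orientable $3$-manifold is the dual complex of a Kulikov degeneration of threefolds. It also follows that, in each dimension at least five, every finitely presented group is the fundamental group of the dual complex of a Kulikov degeneration. The proof carries out Dehn surgery within the class of integral affine structures with positive singularities, and then smooths the associated log Calabi--Yau varieties.
\end{abstract}

\maketitle

\section{Introduction}

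Kulikov \cite{Ku} and Persson--Pinkham \cite{PePi} showed that a maximal degeneration of K3 surfaces has a model whose central fiber is a union of rational surfaces, arranged according to a triangulation of $S^2$. In higher dimensions, the \emph{dual complex} of the central fiber is expected to be the base of the torus fibrations which underlie mirror symmetry. Kontsevich--Soibelman \cite{KS1} conjectured that it is a sphere for maximal degenerations of strict Calabi--Yau manifolds, and Koll\'ar--Xu \cite{KX} proved this for threefolds. There are two kinds of restrictions on such a complex:
\begin{itemize}
\item local ones, which come from the birational geometry of the individual components of the central fiber, and
\item global ones, which come from the Hodge theory and the fundamental group of the general fiber.
\end{itemize}
This paper determines which three-dimensional complexes without boundary occur when no hypothesis is made on the general fiber of a degeneration of threefolds.

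Following \cite{KX}, a \emph{Calabi--Yau degeneration} is a proper flat holomorphic map $\cY\to\D$ to a disk, with connected fibers, such that $(\cY,Y_0)$ is dlt and a multiple of $K_{\cY}$ is trivial. We require, in addition, that \emph{every irreducible component of $Y_0$ be projective}. We do not require $\cY$ to be K\"ahler. The degeneration is \emph{semistable} if $\cY$ is smooth and $Y_0$ is a reduced simple normal crossing divisor, and \emph{Kulikov} if moreover $K_{\cY}$ is trivial.

For surfaces, projectivity of the components already gives a global restriction. If the dual complex of a Kulikov degeneration is a closed surface, then twelve times its Euler characteristic is the sum of the charges of the components, and these are non-negative \cite{FM}. Thus no surface of genus at least two occurs. The analogous statement for integral affine surfaces is due to Leung--Symington \cite{LS}. For projective Kulikov degenerations of any dimension, the dual complex has virtually abelian fundamental group, by the Beauville--Bogomolov theorem \cite{Be}.

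For threefolds, the local restriction says that every vertex link is a finite quotient of a sphere \cite[Prop.~5]{KX}. Suppose that the dual complex is three-dimensional \emph{without boundary}, meaning that each simplex lies in a tetrahedron and each triangle lies in exactly two. Then every link is $S^2$ or $\R\PP^2$. In this paper, a \emph{closed $3$-orbifold} will always mean a compact connected polyhedron with such links. Its singular points are isolated and modeled on $\R^3/\pm1$. Our main result, which combines Theorem \ref{thm:affine}, Proposition \ref{prop:central} and Theorem \ref{thm:smoothing}, says that there is no further restriction.

\begin{theorem}\label{thm:main}
Every closed $3$-orbifold $Q$ is homeomorphic to the dual complex of a Calabi--Yau degeneration $\cY\to\D$ of threefolds with $2K_{\cY}$ trivial. The degeneration can be taken semistable if $Q$ is a manifold, and Kulikov with rational components if $Q$ is an orientable manifold.

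Hence the three-dimensional dual complexes without boundary of Calabi--Yau degenerations of threefolds are exactly the closed $3$-orbifolds.
\end{theorem}

By a theorem of Aitchison (see \cite{PaPe} for a proof), every finitely presented group is the fundamental group of the underlying space of a closed $3$-orbifold. The singular points can be accommodated in a smooth family of higher dimension, and we obtain:

\begin{cor}\label{cor:groups}
Let $n\geq5$. Every closed $3$-orbifold is homeomorphic to the dual complex of a Kulikov degeneration of $n$-folds. In particular, every finitely presented group is the fundamental group of such a dual complex.
\end{cor}

Without the Calabi--Yau condition, dual complexes of arbitrary homotopy type were constructed by Kapovich--Koll\'ar \cite{KK}. Non-projective normal crossing Calabi--Yau varieties were smoothed by Hashimoto--Sano \cite{HS}, Sano \cite{Sa} and Lee \cite{Lee}; their dual complexes are intervals. As far as we know, no Kulikov degeneration of threefolds with projective components was known whose dual complex has a fundamental group that is not virtually solvable.

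The proof has three steps. The first takes place in integral affine geometry. As in the Gross--Siebert program \cite{GS1,GS2}, a central fiber can be built from an integral affine structure with singularities, provided that the singularities are \emph{positive}. Cutting along a flat annulus and regluing by a shear changes the topology, but it creates singular circles which are not positive. The key Proposition \ref{prop:key} replaces such a circle by six positive ones, whenever it is crossed by a suitable closed geodesic. The replacement is supported near the union of the two curves.

In the second step we use these shears twice. We first bend geodesics with them, until a prescribed framed link in a fixed flat orbifold consists of closed geodesics. We then use them to perform surgery on that link. Every closed $3$-orbifold acquires a positive structure in this way (Theorem \ref{thm:affine}).

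In the third step we glue local smoothing models, modulo the smoothing parameter, to a log smooth Calabi--Yau variety $X_0$. In general $X_0$ has no polarization and $H^2(X_0,\cO)\neq0$, so the smoothing theorems of Gross--Siebert \cite{GS2} and Kawamata--Namikawa \cite{KN} do not apply. We use instead the Maurer--Cartan method of Chan--Leung--Ma \cite{CLM} and Felten--Filip--Ruddat \cite{FFR}, in the form given by Felten--Petracci \cite{FP}.

\begin{remark}
We do not treat dual complexes with boundary. We also do not know whether the statement about groups in Corollary \ref{cor:groups} holds for $n=4$, or which closed manifolds of dimension $n\geq4$ arise from Kulikov degenerations of $n$-folds.
\end{remark}

\section*{List of notations}

\begin{center}
\begin{tabular}{lll}
$\Delta$, $H_\pm$, $\rho$ & \S\ref{sub:nodal} & singular locus, half-planes, return map\\
$N(L)$ & \S\ref{sub:tori} & family of $2$-tori with periods $L=(A,B)$\\
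$a\cup b$, $\Sigma$ & \S\ref{sub:shears} & a cross, and the annulus along $a$\\
$P=\R^3/\Gamma$ & \S\ref{sub:flat} & flat orbifold with two singular points\\
$\Lambda$, $f_1,f_2,f_3$ & \S\ref{sub:flat} & integral tangent vectors of $P$, and a basis\\
$\cT$, $M$, $\iota$ & \S\ref{sub:triang} & triangulation, orientation cover, involution\\
$\cV(K)$, $V(K)$ & \S\ref{sub:local} & local smoothing model and its central fiber\\
$X_0$, $\Omega$ & \S\ref{sub:glue} & degenerate Calabi--Yau variety, volume form
\end{tabular}
\end{center}

\section{Integral affine structures with positive singularities}

An \emph{affine structure} on a $3$-manifold is an atlas with transition maps in $\mathrm{GL}_3(\Z)\ltimes\Q^3$. On an orbifold we also allow the chart $\R^3/\pm1$. A function of one variable is \emph{piecewise integral} if it is continuous and piecewise affine, with integer slopes and rational constant terms.

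\subsection{Nodal circles}\label{sub:nodal}
We recall the focus-focus singularity along a curve; see \cite{CBM,GS1}. Let $m\geq1$ be an integer and $g\colon\R\to\R$ a rational piecewise affine function. In $\R^3$ with coordinates $(p,q,r)$, put
\[
\tilde\Delta=\{q=0,\ p=g(r)\},\qquad H_\pm=\{q=0,\ \pm(p-g(r))>0\}.
\]
We give $\R^3\setminus\tilde\Delta$ the affine structure with the two charts
\begin{equation}\label{eq:charts}
(p,q,r)\ \text{ off }\overline{H}_+,\qquad (p-m\min(0,q),\,q,\,r)\ \text{ off }\overline{H}_-.
\end{equation}
Suppose that $g(r+\ell)=g(r)+c$ for rational numbers $c$ and $\ell>0$. Then this structure is preserved by
\begin{equation}\label{eq:return}
\rho(p,q,r)=(p+c+j_1q,\ q,\ r+\ell+j_2q),\qquad j_1,j_2\in\Z.
\end{equation}

\begin{definition}
A \emph{nodal circle} of multiplicity $m$ is a circle with a neighborhood isomorphic to the quotient by $\rho$ of an invariant neighborhood of $\tilde\Delta$. It is \emph{simple} if $m=1$ and $g$ is piecewise integral. A \emph{positive structure} on a $3$-orbifold is an affine structure on the complement of a finite disjoint union $\Delta$ of nodal circles.
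\end{definition}

Positive structures pull back to finite covers. The next lemma is the nodal slide of \cite{Sy,KS2}.

\begin{lemma}\label{lem:simple}
A positive structure can be changed in an arbitrarily small neighborhood of $\Delta$ so that all its nodal circles are simple.
\end{lemma}

\begin{proof}
Choose piecewise integral functions $g_1<\dots<g_m$ uniformly close to $g$, with $g_j(r+\ell)=g_j(r)+c$. Keep the structure off the plane $q=0$. Near a point of this plane which lies to the right of exactly $j$ of the graphs, use the chart $(p-j\min(0,q),q,r)$. This is $\rho$-invariant, and each graph gives a simple nodal circle.
\end{proof}

\subsection{Families of two-tori}\label{sub:tori}
Let $I$ be an interval and let $A,B\colon I\to\R^2$ be piecewise integral, with $\det(A,B)>0$. Assume that $A$ and $B$ never bend at the same point. Write $L=(A,B)$ for the matrix with these columns, and set
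\[
N(L)=(\R^2\times I)/\Z^2,\qquad \mathbf n\cdot(z,q)=(z+L(q)\mathbf n,\,q).
\]
We write $z=s_1A(q)+s_2B(q)$. The \emph{grid} at level $q$ is the union of the circles $s_1=\frac12$ and $s_2=\frac12$ in the torus over $q$.

Away from the levels where $L$ bends, $\Z^2$ acts by integral affine maps and we use $(z,q)$ as a chart. Suppose that $A$ bends at $q_0$. Translation by $B$ is still affine near $q_0$, and we use $(z,q)$ as a chart near the open strip $\{|s_1|<\frac12,\ q=q_0\}$. This extends the affine structure over the torus at level $q_0$, except for the circle $s_1=\frac12$. We treat the bends of $B$ symmetrically.

\begin{definition}
Let $J$ be the jump of the derivative at a bend $q_0$. A bend of $A$ is \emph{positive} if $\det(J,B(q_0))<0$. A bend of $B$ is \emph{positive} if $\det(A(q_0),J)<0$.
\end{definition}

\begin{lemma}\label{lem:bend}
The singular circle of a positive bend is nodal.
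\end{lemma}

\begin{proof}
By symmetry, suppose that $A$ bends at $q_0=0$. Write $J=-me$ with $e$ primitive and $m\geq1$. Since $\det(e,B(0))>0$, the vector $e$ points out of the strip across the line $s_1=\frac12$. Choose integral coordinates $(p,r)$ on $\R^2$ with $\partial_p=e$ and $r(B(0))>0$. The line is then the graph $p=g(r)$ of a rational affine function, and the chart near $H_-$ is $(p,q,r)$. The chart near $H_+$ is $(z-A(q),q)$. Up to an integral affine map this is $(p+m\max(0,q),q,r)$, and subtracting $mq$ from the first entry gives \eqref{eq:charts}. Translation by $B(q)$ has the form \eqref{eq:return}.
\end{proof}

\subsection{Replacing a shear by positive singularities}
We now consider a bend of $A$ whose jump is parallel to $B$. Such a bend is not positive.

\begin{prop}\label{prop:key}
Let $L_0(q)=(A_0+h(q)B_0,\,B_0)$ be piecewise integral, where $h(0)=0$ and $h$ bends only at $0$. Let $U\subset N(L_0)$ be a neighborhood of the grid at level $0$. Then $N(L_0)$ has a positive structure which agrees with the given affine structure outside a compact subset of $U$.
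\end{prop}

\begin{proof}
Write $A_0=\alpha e_1$ and $B_0=\beta e_2$, with $\alpha,\beta>0$ and $e_1,e_2\in\Z^2$. We compute in the basis $e_1,e_2$, which changes determinants only by a positive factor. Fix an integer $C>\max(\alpha,\beta)$. For a large integer $n$, put
\[
\epsilon=C/n^2,\qquad \chi(q)=\max(0,\epsilon-|q|),
\]
and define $L=(A,B)$ by
\begin{equation}\label{eq:key}
A(q)=(\alpha,\beta h(q))+\chi(q)\,(-1,n),\qquad B(q)=(0,\beta)+\chi(q-\delta)\,(-n,-1).
\end{equation}
Let $k$ be the jump of $\beta h'$ at $0$. For $\delta=0$, the determinants which test positivity are
\[
\begin{array}{c|c|c}
 & \text{bend of }A & \text{bend of }B\\ \hline
q=\pm\epsilon & -\beta & -\alpha+n\beta h(\pm\epsilon)\\
q=0 & 2(\beta-\epsilon)+n\epsilon(k-2n) & 2(\alpha-\epsilon)-2n^2\epsilon
\end{array}
\]
As $n\to\infty$, they tend to $-\beta$, $-\alpha$, $2\beta-2C$ and $2\alpha-2C$. So they are negative for large $n$. They remain negative for a sufficiently small rational $\delta\in(0,\epsilon)$, and then the six bends occur at different levels. By Lemma \ref{lem:bend}, the structure on $N(L)$ is positive. Moreover, $L=L_0$ for $|q|\geq2\epsilon$, and $\|L-L_0\|=O(1/n)$.

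It remains to localize the change. Choose $\eta>0$ so that $U$ contains all points with $|q|\leq\eta$ outside the box $|s_1|,|s_2|<\frac12-\eta$. Choose a Lipschitz function $\theta$ which vanishes on $[-\frac12+\eta,\frac12-\eta]$ and satisfies $\theta(s+1)=\theta(s)+1$. Both choices are independent of $n$. For $z=L_0(q)s$, set
\[
F(z,q)=\Big(z+(L(q)-L_0(q))\binom{\theta(s_1)}{\theta(s_2)},\ q\Big).
\]
For large $n$ this is, on each level, the identity plus a contraction. Hence it is a homeomorphism. It intertwines the two actions of $\Z^2$, so it descends to a homeomorphism $N(L_0)\to N(L)$. It is the identity for $|q|\geq2\epsilon$. It is also the identity on the box, which lies in the interior of the fundamental parallelogram of $L$ for large $n$. The pullback by $F$ of the structure on $N(L)$ is therefore as required.
\end{proof}

\begin{remark}
At a positive bend the derivative of the area $\det L$ decreases. This loss is recovered between the bends, where $(\det L)''=2\det L'$ is large because $L$ rotates quickly. There is no such term for a family of circles, in agreement with the restriction on surfaces. The spaces $N(L)$ are tropical counterparts of families of non-algebraic complex $2$-tori with degenerate fibers of Mumford type \cite{Mu}. Such families also underlie the recent complex structures on $S^6$; see \cite{En}.
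\end{remark}

\subsection{Shears along annuli}\label{sub:shears}
A \emph{flat loop} is an embedded closed geodesic with trivial linear holonomy in the non-singular part of an affine structure. Parallel transport gives it a framing. A \emph{cross} $a\cup b$ consists of two flat loops which meet in exactly one point, this point being rational and the two directions being distinct.

The developing map identifies a neighborhood of a cross with a neighborhood of the grid at level $0$ in $N(A_0,B_0)$. Here $A_0,B_0$ are constant, and $a$ is the circle $s_1=\frac12$. Write $B_0=\ell d$ with $d$ primitive and $\ell>0$, and consider the annulus $\Sigma=\{s_1=\frac12,\ |q|\leq3\epsilon\}$ for a small rational $\epsilon>0$.

For a piecewise integral function $\tau$, the \emph{shear along $a$} replaces $N(A_0,B_0)$ by $N(A_0+\tau(q)d,B_0)$. In other words, we cut along $\Sigma$ and reglue after a translation by $\tau(q)d$. We use two kinds of $\tau$. For both, the regluing is the identity near $\partial\Sigma$.
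\begin{enumerate}
\item A \emph{deflection} has $\tau(q)=\pm q$ for $|q|\leq\epsilon$ and $\tau=0$ for $|q|\geq2\epsilon$, with $\tau$ affine in between. The circle $a$ is reglued by the identity. Parallel transport across $\Sigma$ at a point of $a$ becomes the transvection $1\pm d\otimes dq$, with a sign that we can choose.

The manifold does not change. Indeed, the translation by $\tau(q)d$ can be damped to zero in a thin collar on one side of $\Sigma$. The derivative of the resulting homeomorphism lies in the contractible group $\{1+d\otimes\xi\mid\xi(d)=0\}$.

\item A \emph{twist} has $\tau=0$ for $q\leq0$ and $\tau=\pm\ell$ for $q\geq\epsilon$, with $\tau$ affine in between and $\ell/\epsilon\in\Z$. The regluing is a Dehn twist of $\Sigma$. Hence the manifold changes by surgery on $a$, with coefficient $+1$ or $-1$ (as we choose) relative to the parallel framing.
\end{enumerate}

\begin{lemma}\label{lem:shear}
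Let $U$ be a neighborhood of a cross $a\cup b$ in a positive structure. For sufficiently small $\epsilon$, the result of a deflection or a twist along $a$ can be changed inside $U$ to a positive structure. For a deflection, this change can be made away from any given compact set which misses $b$ and meets $\Sigma$ only in points of $a$.
\end{lemma}

\begin{proof}
At each bend $q_0$ of $\tau$, the value $\tau(q_0)$ is within $\epsilon$ of $\ell\Z$. After subtracting the corresponding multiple of $B_0$ from the first period, we are in the situation of Proposition \ref{prop:key} near level $q_0$. The grid at this level consists of a circle in $\Sigma$ and a closed geodesic within $O(\epsilon)$ of $b$. For a deflection $q_0\neq0$, so the grid misses the given compact set. Apply Proposition \ref{prop:key} in small disjoint neighborhoods of these grids.
\end{proof}

\section{Dehn surgery on positive structures}

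\subsection{A flat orbifold}\label{sub:flat}
Let $\Gamma$ be the group generated by the translations $\Z^3$ and the glide reflections
\begin{gather*}
\gamma_1(y)=(y_1+\tfrac12,\,y_2,\,\tfrac12-y_3),\qquad
\gamma_2(y)=(\tfrac12-y_1,\,y_2+\tfrac12,\,y_3),\\
\gamma_3(y)=(y_1,\,\tfrac12-y_2,\,y_3+\tfrac12).
\end{gather*}
Taking the linear part $\gamma\mapsto\gamma_\lin$ identifies $\Gamma/\Z^3$ with the group of diagonal sign matrices. If $\gamma_\lin\neq\pm1$, then $\gamma$ shifts some coordinate by an element of $\frac12+\Z$, so it has no fixed point. The elements with $\gamma_\lin=-1$ are the inversions in the points of $\frac12\Z^3$, and these points form two orbits. Thus $P=\R^3/\Gamma$ is a closed $3$-orbifold with two singular points.

We give $P$ the affine structure whose integral tangent vectors form the $\Gamma$-invariant lattice $\Lambda$ with basis
\[
f_1=(-1,1,1),\qquad f_2=(1,-1,1),\qquad f_3=(1,1,-1).
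\]
This choice ensures that a general closed geodesic in the direction $f_j$ is embedded. The \emph{elementary transvections} $1\pm f_j\otimes f_k^*$, $j\neq k$, generate $\mathrm{SL}(\Lambda)$. All links below avoid the singular points of the orbifold.

\subsection{Framed links as closed geodesics}

\begin{definition}
An \emph{elementary polygon} is an embedded closed polygon in $P$ with a lift $x_0,x_1,\dots,x_N=\gamma x_0$, $\gamma\in\Gamma$, together with a vector $v\notin\R f_2$ and \emph{frames} $h_0,\dots,h_N\in\mathrm{SL}(\Lambda)$, such that:
\begin{enumerate}
\item $x_{i+1}-x_i$ is a positive multiple of $v_i:=h_iv$;
\item $h_i=E_ih_{i-1}$, where $E_i=1+\epsilon_i\,d_i\otimes\xi_i$, with $\epsilon_i\in\{0,\pm1\}$ and $(d_i,\xi_i)=(f_j,f_k^*)$ for some $j\neq k$;
\item $h_N=\gamma_\lin h_0$.
\end{enumerate}
One vertex with $\epsilon_i=0$ is \emph{marked}. The polygon is framed by the vectors $h_if_2$, where at each vertex we round the corner and interpolate linearly from $h_{i-1}$ to $h_i$.
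\end{definition}

\begin{lemma}\label{lem:polygon}
Every framed link in $P$ is isotopic, within any given neighborhood, to a union of elementary polygons. The marked vertices can be placed arbitrarily near given points of the components. We may also assume that each polygon has three disjoint runs of consecutive edges such that the directions in each run span $\R^3$.
\end{lemma}

\begin{proof}
Take $v=f_1$ and $h_0=1$. Lift a component to a path from $x_0$ to $\gamma x_0$. Since the component is framed, $\gamma$ preserves orientation. So $\gamma_\lin$ is a product of elementary transvections. This product gives an arbitrarily small polygonal arc satisfying (1) and (2), with initial frame $1$ and final frame $\gamma_\lin$. Consecutive edges never have opposite directions, so the arc is embedded if each edge is much longer than all the earlier ones. Any two framed arcs in a ball are ambient isotopic. Hence we may assume that the lifted component ends with this arc.

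Approximate the rest of the lift by a staircase with edges parallel to the $f_j$, starting and ending in the direction $f_1$. At a corner from the direction $u$ to the direction $u'$, where $u,u'\in\{\pm f_j\}$, use the quarter turn
\begin{equation}\label{eq:turn}
(1+u'\otimes u^*)(1-u\otimes u'^*)(1+u'\otimes u^*).
\end{equation}
The successive directions are $u$, $u+u'$, $u'$, $u'$. Geometrically, we have only cut off the corner by a short edge.

After the last corner, the frame is a signed permutation of determinant one which fixes $f_1$. Using \eqref{eq:turn} with $u=f_2$ and $u'=\pm f_3$ along a straight stretch leaves the direction unchanged and rotates the framing by a quarter turn. By inserting such turns we obtain both the frame $1$ and the prescribed framing. Finally, we can subdivide an edge to create the marked vertex, and include extra steps in the staircase to create the three runs.
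\end{proof}

We postpone the proof of the following general position statement to Appendix \ref{app}.

\begin{lemma}\label{lem:generic}
After an arbitrarily small perturbation, the polygons of Lemma \ref{lem:polygon} have rational vertices, and there are pairwise disjoint crosses $a_i\cup b_i$ in $P$, one for each vertex $x_i$, such that:
\begin{enumerate}
\item $a_i$ is the closed geodesic through $x_i$ in the direction $d_i$, and $b_i$ is parallel to $\ker\xi_i$;
\item $a_i$ meets the polygons only at $x_i$, and $b_i$ misses them;
\item no edge is parallel to any of the planes $\langle f_j,f_k\rangle$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:steer}
Let a framed link in $P$ be given, with a point chosen on each component. After an isotopy within any given neighborhood of the link, $P$ has a positive structure in which:
\begin{enumerate}
\item each component $K$ is a flat loop whose parallel framing is the given one;
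\item the components belong to pairwise disjoint crosses $K\cup c_K$.
\end{enumerate}
Here $c_K$ can be taken to be a closed geodesic of the original flat structure, in a direction $(\pm1,\pm1,\pm1)$, passing arbitrarily near the chosen point of $K$.
\end{prop}

\begin{proof}
Apply Lemmas \ref{lem:polygon} and \ref{lem:generic}. At a vertex with $E_i=1\pm f_j\otimes f_k^*$, perform a deflection along $a_i$, with $dq=f_k^*$ and with $\Sigma$ parallel to $\langle f_j,f_k\rangle$. For small $\epsilon$ the polygons meet $\Sigma$ only at $x_i$. They cross it transversally there, because $v_i-v_{i-1}$ is tangent to $\Sigma$ and $v_i$ is not. Choose the sign so that parallel transport along the polygon at $x_i$ is $E_i$.

The frames $h_i$ are now parallel along each polygon. So the polygon is a closed geodesic, and its linear holonomy is trivial because $h_N=\gamma_\lin h_0$. Under the homeomorphisms in \S\ref{sub:shears}(1), its parallel framing is the one defined by interpolation. By Lemma \ref{lem:shear}, we can make the structure positive without changing it near the polygons or near the loops $a_i$ at the marked vertices. These last loops are the $c_K$.
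\end{proof}

\subsection{Existence of positive structures}
We need the following form of the Lickorish--Wallace theorem; compare \cite{Li1,Li2}.

\begin{lemma}\label{lem:LW}
Let $Q_0,Q_1$ be closed $3$-orbifolds with the same number of singular points, whose regular parts are both orientable or both non-orientable. Then $Q_1$ is obtained from $Q_0$ by surgery on a framed link.
\end{lemma}

\begin{proof}
Remove cone neighborhoods of the singular points to get manifolds $W_0,W_1$ with the same boundary. The closed $3$-manifold $W_0\cup W_1$ bounds a compact connected $4$-manifold, which can be oriented in the orientable case. View it as a cobordism relative to the boundary, with handles of indices $1$, $2$ and $3$.

The level above the $1$-handles is the connected sum of $W_0$ with some $S^2$-bundles over $S^1$. We may take these bundles to be trivial. This is clear in the orientable case. In the other case, the two bundles have homeomorphic connected sums with $W_0$. So this level is obtained from $W_0$ by surgery on an unlink. Similarly, the level below the $3$-handles is obtained from $W_1$ by surgery. The $2$-handles relate the two levels by surgery, and being related by surgery is an equivalence relation.
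\end{proof}

\begin{theorem}\label{thm:affine}
Every closed $3$-orbifold $Q$ has a positive structure.
\end{theorem}

\begin{proof}
Choose a regular point $x^*\in P$. Choose a small ball $D\subset P$ which misses all the closed geodesics through $x^*$ in the directions $(\pm1,\pm1,\pm1)$. Surgery on a $0$-framed unknot $O\subset D$ gives $P_0=P\#(S^1\times S^2)$.

The number of singular points of $Q$ is even, say $2k$, because the boundary of a compact $3$-manifold has even Euler characteristic. Define a connected finite orbifold cover $P'\to P_0$ as follows.
\begin{itemize}
\item If $k\geq1$, take the $k$-fold cyclic cover given by the summand $S^1\times S^2$.
\item If $Q$ is an orientable manifold, take the cover induced by $\Z^3\subset\Gamma$.
\item If $Q$ is a non-orientable manifold, take the cover induced by $\langle\Z^3,\gamma_1\rangle\subset\Gamma$.
\end{itemize}
In each case, all lifts of a loop in $P\setminus D$ with holonomy in $\Z^3$ are closed.

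By Lemma \ref{lem:LW}, $Q$ is obtained by surgery on a framed link $\mathcal L'\subset P'$. After an isotopy, $\mathcal L'$ misses the preimage of the solid torus glued in along $O$, and it maps injectively to a framed link $\mathcal L\subset P\setminus O$. We may also assume that every component of $\mathcal L$ passes very near $x^*$.

Change each framing of $O\cup\mathcal L$ by one, and apply Proposition \ref{prop:steer}. We can keep $O$ inside $D$, and keep $c_K$ outside $D$ for each component $K$ of $\mathcal L$. A twist along $O$ of the appropriate sign, followed by Lemma \ref{lem:shear}, gives a positive structure on $P_0$ in which the $K\cup c_K$ are still crosses. Pull it back to $P'$. Since the lifts of $c_K$ are closed, the components of $\mathcal L'$ belong to pairwise disjoint crosses. Twists along these components perform the required surgery, and Lemma \ref{lem:shear} makes the resulting structure on $Q$ positive.
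\end{proof}

\section{Construction of the degenerate Calabi--Yau variety}

From now on, $Q$ carries a positive structure whose nodal circles are simple. Such a structure exists by Theorem \ref{thm:affine} and Lemma \ref{lem:simple}. The construction below is a variant of the fan picture of \cite{GS1}. We place $\Delta$ in the $1$-skeleton, so that the result is log smooth everywhere.

\subsection{Unimodular triangulations}\label{sub:triang}
The affine charts, together with the coordinates $(p,q,r)$ near $\Delta$, have rational piecewise affine transition maps. Hence $Q$ has a triangulation $\cT$ by rational affine simplices. We choose it so that:
\begin{itemize}
\item the singular points of $Q$ are pairwise non-adjacent vertices;
\item $\Delta$ is a subcomplex;
\item every closed vertex star which meets $\Delta$ lies in the model neighborhood of a nodal circle, and each of its simplices lies on one side of $q=0$.
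\end{itemize}
After dilating all charts by an integer, the vertices and the translation parts of the transition maps are integral.

By the theorem of Knudsen--Mumford--Waterman \cite[Ch.~III, Thm.~4.1]{KKMS}, some integer dilation of any finite complex of lattice polytopes has a projective subdivision into unimodular simplices. So we may assume that $\cT$ is unimodular.

If $Q$ is an orientable manifold, let $M=Q$ and $\iota=\mathrm{id}$. Otherwise, let $M\to Q$ be the orientation double cover, branched at the singular points, and let $\iota$ be its involution. Then $M$ is a closed connected oriented manifold with a positive structure and a unimodular triangulation $\cT_M$. When $\iota\neq\mathrm{id}$, the only simplices that it preserves are the vertices over the singular points. Near each of them it acts by $-1$.

\subsection{Local smoothing models}\label{sub:local}
Let $\sigma\in\cT_M$ be disjoint from $\Delta$. Let $S_\sigma$ be the monoid of integral affine functions near $\sigma$ which are non-negative on $\sigma$, and let $t$ be the monomial of the constant function $1$. We set
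\[
U_\sigma=\Spec\C[S_\sigma]/(t),
\]
with the log structure given by $S_\sigma$.

Near a nodal circle, let $K$ be a finite complex of lifted simplices in $\R^3$. Let $K_\pm$ be the subcomplex lying in $\overline H_\pm$, so that $K_+\cap K_-$ lies in $\tilde\Delta$. For $\sigma\in K$, write $\cone(\sigma)\subset\R^4$ for the cone over $\sigma\times\{1\}$. We define two toric varieties.
\begin{itemize}
\item $T(K)$ has torus coordinates $(x,w,u,t)$, and its fan consists of the $\cone(\sigma)$. Since each simplex lies on one side of $q=0$, the function $w$ is a morphism to $\PP^1$.
\item $T'(K)$ has torus coordinates $(x,\zeta,u,t)$. Put $e_-=(0,1,0,0)$ and $e_+=(1,1,0,0)$. The fan consists of the faces of
\begin{align*}
&\cone(\sigma)+\R_{\geq0}e_\pm &&(\sigma\in K_\pm),\\
&\cone(\sigma)+\R_{\geq0}e_-+\R_{\geq0}e_+ &&(\sigma\in K_+\cap K_-).
\end{align*}
\end{itemize}
To see that the latter cones form a fan, fix the second coordinate to be $s>0$ and the last to be $1$. In this slice $K_-$ stays in place, $K_+$ is moved by $s$ in the positive $p$-direction, and the remaining cones lie in the gap. The cones are unimodular. For an edge of $\tilde\Delta$ this uses that $g$ has integer slopes, so that the values of $r$ at its ends differ by one.

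Over $w\neq0,\infty$ and over $\zeta\neq0$ respectively, both varieties are the product of $\C^*$ with the toric threefold of $K_+\cup K_-$. We glue them by $\zeta=1+w$ to obtain
\[
\cV(K)=T(K)|_{w\neq-1}\ \cup\ T'(K)|_{\zeta\neq1}\longrightarrow\PP^1.
\]
This is a smooth variety, and $t=0$ is a reduced simple normal crossing divisor in it. Let $V(K)$ be this divisor with its induced log structure. Its strata correspond to the simplices of $K$, and they are rational. Subcomplexes of $K$ give open subschemes, compatibly with intersections.

The return map \eqref{eq:return} lifts to the isomorphism $\cV(K)\to\cV(\rho K)$ given by
\begin{equation}\label{eq:lift}
(x,w,u,t)\mapsto(t^cw^{j_1}x,\ w,\ t^\ell w^{j_2}u,\ t).
\end{equation}
On $T(K)$ this is toric. On $T'(K)|_{\zeta\neq1}$ it is a toric map followed by the torus action of the units $w^{j_1},w^{j_2}$.

\begin{lemma}\label{lem:compare}
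If $\sigma\in K$ misses $\tilde\Delta$, there is an isomorphism of log schemes $V(\sigma)\cong U_\sigma$ over the standard log point. These isomorphisms are compatible with faces and with \eqref{eq:lift}.
\end{lemma}

\begin{proof}
The set $\sigma_0=\sigma\cap\{q=0\}$ lies in $H_-$ or in $H_+$. If $\sigma_0\subset H_-$, then $\cV(\sigma)$ agrees with $T(\sigma)$ near $t=0$. Its monomials correspond to the affine functions of the first chart in \eqref{eq:charts}.

If $\sigma_0\subset H_+$, put $x'=x/(1+w)$. In the coordinates $(x',\zeta,u,t)$ the ray $e_+$ becomes $(0,1,0,0)$. On $T(\sigma)|_{w\neq-1}$ we have
\[
x'=x\,(1+w)^{-1}\ \text{ if }q\geq0\text{ on }\sigma,\qquad x'=xw^{-1}(1+w^{-1})^{-1}\ \text{ if }q\leq0\text{ on }\sigma.
\]
In each case the last factor is a unit depending only on $w$, so it acts as an automorphism through the torus action. Thus, near $t=0$, $\cV(\sigma)$ is the toric variety of $\sigma$ in the second chart of \eqref{eq:charts}, with coordinates $(x',w,u,t)$.

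Both descriptions apply only when $\sigma_0$ is empty. In that case $w$ or $w^{-1}$ is divisible by $t$, so the unit above is $1$ modulo $t$. The two descriptions therefore give the same isomorphism of central fibers, including their log structures. A description which applies to $\sigma$ also applies to its faces, and \eqref{eq:lift} is monomial in both. This proves the compatibilities.
\end{proof}

\subsection{Gluing}\label{sub:glue}
For a simplex $\sigma$ which meets $\Delta$, set $U_\sigma=V(\sigma)$. By \eqref{eq:lift}, this does not depend on the lift of $\sigma$. By Lemma \ref{lem:compare}, we can glue $U_\sigma$ to $U_{\sigma'}$ along $U_{\sigma\cap\sigma'}$ for all $\sigma,\sigma'\in\cT_M$. Let $X_0$ be the resulting log scheme.

\begin{prop}\label{prop:central}
The scheme $X_0$ is a proper simple normal crossing threefold with rational strata and dual complex $\cT_M$. It is log smooth and saturated over the standard log point, and its log canonical bundle has a nowhere vanishing section $\Omega$.

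If $\iota\neq\mathrm{id}$, then $\iota$ acts on $X_0$ with $\iota^*\Omega=-\Omega$. Its fixed points are isolated and lie in the smooth locus.
\end{prop}

\begin{proof}
Log smoothness, saturation and the description of the strata follow from the local models. Let $X_v$ be the component of a vertex $v$. If the star of $v$ misses $\Delta$, then $X_v$ is the toric variety of a complete fan. Otherwise $X_v$ is a component of $V(K)$, where $K$ is the star of $v$. It is proper over $\PP^1\setminus\{-1\}$, because the cones of $T(K)$ cover a neighborhood of $(v,1)$. It is proper over $\PP^1\setminus\{0,\infty\}$ as well. Indeed, either it is empty there, or $q(v)=0$ and the cones of $T'(K)$ cover a neighborhood of $(v,1)$ in the half-space where the second coordinate is non-negative. So every component is proper, and hence $X_0$ is separated and proper.

On the toric charts, the orientation of $M$ gives a generator $\Omega$ of the log canonical bundle. On $\cV(K)$ we take
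\[
\Omega=\pm\,d\log x\wedge d\log w\wedge d\log u=\pm\,\frac{\zeta}{w}\,d\log x\wedge d\log\zeta\wedge d\log u,
\]
with the sign given by the orientation. This is a generator on $T(K)$. It is also a generator on $T'(K)|_{\zeta\neq1}$, because $\zeta$ cancels the simple poles along the two horizontal divisors given by $e_\pm$. Replacing $x$ by $x'$ does not change $\Omega$, and neither does \eqref{eq:lift}. So these forms glue.

All choices were made on $Q$, so $\iota$ acts on $X_0$. It changes the sign of $\Omega$ because it reverses orientation. A fixed point lies in the open stratum of a fixed vertex. This stratum is a torus on which $\iota$ acts by inversion.
\end{proof}

\section{From smoothing to dual complexes}

\subsection{Smoothing of the central fiber}
We use the following theorem. It requires neither a polarization nor any vanishing of cohomology.

\begin{theorem}[{\cite[Thm.~1.1]{FP}}, building on \cite{CLM,FFR}]\label{thm:BTT}
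Let $X_0$ be a proper, log smooth and saturated log scheme over the standard log point over $\C$, with trivial log canonical bundle. Then its functor of log smooth deformations over Artinian local $\C[[t]]$-algebras is smooth.
\end{theorem}

\begin{theorem}\label{thm:smoothing}
There is a proper holomorphic map $\cX\to\D$, with $\cX$ smooth and $K_{\cX}$ trivial, whose central fiber is the simple normal crossing divisor $X_0$. The other fibers satisfy $h^i(X_t,\cO)=b_i(M)$.

If $\iota\neq\mathrm{id}$, it extends to an involution of $\cX$ over $\D$. This involution fixes only finitely many sections, which avoid the singular locus of $X_0$, and it acts by $-1$ on a generator of $K_{\cX}$.
\end{theorem}

\begin{proof}
We first construct an $\iota$-equivariant formal log smooth deformation. Suppose that it is given modulo $t^k$. By Theorem \ref{thm:BTT} it has liftings modulo $t^{k+1}$. Their isomorphism classes form a complex affine space, so one class is fixed by $\iota$. The obstruction to making this lifting equivariant lies in the second cohomology of $\langle\iota\rangle$ with coefficients in a complex vector space, so it vanishes.

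Taking the quotient gives a flat formal deformation of the compact complex space $Y_0=X_0/\iota$. The space $Y_0$ has a versal analytic deformation \cite{Gr}. Applying Artin's approximation theorem \cite{Ar} to the formal arc in its base, we obtain a proper flat family $\cY\to\D$ which agrees with the formal one modulo $t^2$. We shrink $\D$ freely in what follows.

At a point of $Y_0$ which is not the image of an isolated fixed point, the first-order deformation has embedding dimension four. Hence so does $\cY$, and $\cY$ is smooth there. At the remaining points, $\cY$ is locally $(\C^3/\pm1)\times\D$, since isolated quotient singularities of dimension at least three are rigid \cite{Sc}. The cover $X_0\to Y_0$ is \'etale away from these points. It therefore extends to a cover $\cX\to\cY$ with $\cX$ smooth, and $\iota$ extends with the stated fixed locus.

The strata of $X_0$ are smooth, complete and rational. So the Mayer--Vietoris spectral sequence shows that the composition
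\[
H^i(M,\C)\to H^i(X_0,\C)\to H^i(X_0,\cO)
\]
is an isomorphism. Since $\cX$ retracts onto $X_0$, the restriction $H^i(\cX,\cO)\to H^i(X_0,\cO)$ is surjective for every $i$. By cohomology and base change, $h^i(X_t,\cO)=b_i(M)$ for all $t$.

Serre duality now gives $h^0(X_t,\omega_{X_t})=1$ for all $t$. The dualizing sheaf of $X_0$ is its log canonical bundle. Hence $\Omega$ extends to a section of $\omega_{\cX/\D}$, which is nowhere zero after shrinking $\D$. If $\iota\neq\mathrm{id}$, we replace this section by its anti-invariant part.
\end{proof}

\subsection{Projectivity of the components}

\begin{lemma}\label{lem:projective}
After a finite base change and an $\iota$-equivariant toroidal modification, the family of Theorem \ref{thm:smoothing} keeps the stated properties and all components of its central fiber are projective and rational. The triangulation $\cT$ is replaced by a subdivision.
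\end{lemma}

\begin{proof}
For a vertex $v$, let $\Phi_v$ be the complete fan of tangent cones at $v$, taken in the coordinates $(p,q,r)$ if $v\in\Delta$. We first find a refinement $\Phi'_v$ whose associated modification $X'_v\to X_v$ is a projective variety.

If $v\notin\Delta$, then $X_v$ is the toric variety of $\Phi_v$, by the descriptions in the proof of Lemma \ref{lem:compare}. We take for $\Phi'_v$ the fan of a rational hyperplane arrangement refining $\Phi_v$.

If $v\in\Delta$, the gluing in \S\ref{sub:local} assigns a variety to every complete fan which has the plane $q=0$ and the two rays of $\tilde\Delta$ as subfans, compatibly with refinement. Let $\Phi_0$ be the fan whose eight maximal cones are spanned by one of these two rays, one of $\pm\partial_p$ and one of $\pm\partial_q$. Its variety is the blow-up of the product of a Hirzebruch surface with $\PP^1$ along the curve $\{x=0,\ w=-1\}$, so it is projective. We take for $\Phi'_v$ the fan of a rational arrangement refining both $\Phi_v$ and $\Phi_0$.

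Embed $\cT$ linearly in a simplex and cut it by sufficiently many rational hyperplanes. This gives a projective subdivision whose lift to $M$ refines $\Phi'_v$ at every $v$. Dilate and subdivide further by the theorem of Knudsen--Mumford--Waterman. By \cite[Ch.~II]{KKMS}, the result defines a base change and a projective toroidal modification, whose total space is smooth and whose central fiber is reduced with simple normal crossings. The relative log canonical bundle pulls back, so the canonical bundle remains trivial. Over the smooth locus of $X_0$ nothing changes except for the base change.

Each new component is rational, and it is projective over a stratum of $X_0$. Strata of dimension at most two are smooth and complete, hence projective. If the stratum is $X_v$, the projective morphism to $X_v$ factors through $X'_v$. So the new component is projective over $X'_v$, and is itself projective.
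\end{proof}

\subsection{The dual complexes}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cX$ be the family of Lemma \ref{lem:projective}, and put $\cY=\cX/\iota$. The components of $Y_0$ are projective. Two distinct components of $X_0$ which are exchanged by $\iota$ are disjoint, because $\cT$ is a simplicial complex. So $(\cY,Y_0)$ has simple normal crossings away from the images of the fixed sections. Near these it is $((\C^3/\pm1)\times\D,\{t=0\})$. Hence the pair is dlt, and its dual complex is $\cT_M/\iota=\cT$. The square of the generator of $K_{\cX}$ descends and trivializes $2K_{\cY}$. If $Q$ is a non-orientable manifold, then $\iota$ acts freely. If $Q$ is an orientable manifold, then $\cY=\cX$.

Conversely, in any Calabi--Yau degeneration of threefolds, the link of a vertex is the dual complex of a projective log Calabi--Yau pair of dimension three. By \cite[Prop.~5]{KX} it is the quotient of a sphere by a finite orthogonal group. If the dual complex is three-dimensional without boundary, this quotient is a closed surface covered by $S^2$ with branching, so it is $S^2$ or $\R\PP^2$.
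\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
If $Q$ is an orientable manifold, multiply $\cX$ by an abelian variety. Otherwise, let $S$ be a projective K3 surface with an Enriques involution $\iota_S$. This involution is free and acts by $-1$ on the holomorphic $2$-form. Therefore
\[
(\cX\times S)/(\iota\times\iota_S)\longrightarrow\D
\]
has smooth total space and trivial canonical bundle. Its central fiber is a simple normal crossing divisor with projective components and dual complex $\cT$. This proves the first statement for $n=5$, and products with abelian varieties give all larger $n$. The second statement follows from Aitchison's theorem \cite{PaPe}.
\end{proof}

\appendix

\section{General position of the auxiliary geodesics}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:generic}]
We first allow real parameters. The lengths in any one of the three runs can be adjusted to keep a polygon closed under a small change of the other data. So we may perturb each vector $v$ until it lies in no rational plane. The same then holds for every $v_i$, which gives (3).

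Fix these vectors. The positions and edge lengths of the polygons now range over an open subset $Z$ of a real affine space. Consider two vertices, or a vertex and an edge, of the same polygon. By deleting the interior of a suitable run we get an arc containing both. A lift of this arc can be translated, and its edge lengths can be varied, freely within $Z$. Different polygons move independently. Hence, outside countably many hyperplanes in $Z$, we have
\begin{equation}\label{eq:irr}
\xi(x)+\xi'(x')\notin\Q
\end{equation}
for all lifts $x,x'$ of distinct vertices and all rational covectors $\xi,\xi'$, not both zero. Indeed, on a common arc, a translation changes the left side if $\xi+\xi'\neq0$, and a change of one length does so otherwise. We assume \eqref{eq:irr} from now on.

\emph{The loops $a_i$.} If two lines with rational directions meet, some non-zero rational covector takes the same constant value on both. So \eqref{eq:irr} shows that the $a_i$ are pairwise disjoint. It also shows that they miss the singular points of $P$.

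Suppose that the line $x_i+\R d_i$ meets its image under some $\gamma\in\Gamma$ with $\gamma_\lin\neq1$. Choose a rational $\xi\neq0$ which vanishes on $d_i$ and $\gamma_\lin d_i$. Then $\xi(\gamma x_i)=\xi(x_i)$, and \eqref{eq:irr} forces $\xi\circ\gamma_\lin=\xi$. This is impossible for $\gamma_\lin=-1$. It is impossible for a half turn, because all entries of $d_i$ are non-zero. For a reflection, say $\gamma\equiv\gamma_1$ modulo $\Z^3$, we may take $\xi=y_1\pm y_2$. Then $\xi(\gamma x_i)-\xi(x_i)\in\frac12+\Z$, a contradiction. So each $a_i$ is a flat loop.

\emph{The edges.} If the edge $[x_j,x_{j+1}]$ meets $\gamma(x_i+\R d_i)$, then
\[
\det(x_j-\gamma x_i,\ \gamma_\lin d_i,\ v_j)=0.
\]
This is an affine condition on $Z$. After discarding countably many hyperplanes, we need only consider the case where it holds identically. Then the vertex and the edge belong to the same polygon, and we place them on a common freely movable arc.

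If $\gamma_\lin\neq1$, the image of $1-\gamma_\lin$ contains a coordinate vector $e$, and $\det(e,\gamma_\lin d_i,v_j)\neq0$. So translating the arc changes the determinant. Thus $\gamma$ is the translation by some $\lambda\in\Z^3$. Varying the lengths shows that all edges between $x_i$ and the given edge are parallel to the plane $\langle d_i,v_j\rangle$. Hence so is $\lambda$. The only rational direction in this plane is $d_i$. It follows that $\gamma$ preserves the line $x_i+\R d_i$. Consecutive vectors $v_l$ differ by multiples of rational vectors, so along this part of the polygon they all agree modulo $d_i$. This part therefore moves monotonically away from the line, and meets it only at $x_i$.

\emph{The loops $b_i$.} We work in $\R^3/\Z^3$. Let $\Pi_i$ be the $2$-torus through $x_i$ parallel to $\ker\xi_i$. By cyclic symmetry, suppose that $\xi_i=f_1^*=\frac12(y_2+y_3)$. Then $d_i\in\{f_2,f_3\}$ and $(1,0,0)$ form a basis of $\Z^3\cap\ker\xi_i$. So every circle in $\Pi_i$ with direction $(1,0,0)$ meets $a_i$ exactly once.

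The torus $\Pi_i$ contains no rational point, by \eqref{eq:irr}. It differs from every other torus $\gamma\Pi_j$, $\gamma\in\Gamma/\Z^3$. This follows from \eqref{eq:irr}, except when $j=i$ and $\gamma=\gamma_2$, and $\gamma_2$ shifts $y_2+y_3$ by $\frac12$.

We choose the $b_i\subset\Pi_i$ one after another, so that $b_i$ lies in none of these other tori. Consider all the $\Gamma$-images of the polygons, of the loops $a_j$, and of the loops $b_j$ already chosen. Apart from $a_i$ itself, they meet $\Pi_i$ in a finite set. For the other images of $a_i$, this holds because $\Pi_i\cap\gamma\Pi_i$ is empty or has direction $(1,0,0)$. A general circle $b_i$ in this direction misses the finite set and lies in none of the other tori. It is then disjoint from its own non-trivial images, which are parallel circles in those tori. Thus the $a_i\cup b_i$ embed disjointly in $P$ and satisfy (1) and (2).

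These properties persist under small perturbations. We may therefore replace each $v$ by a nearby rational vector. The closing conditions then become rational linear equations in the positions and lengths, and they have rational solutions nearby. Finally, we move each $b_i$ to a nearby rational position.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem{Be} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{CBM} R.~Casta\~no Bernard and D.~Matessi, \emph{Lagrangian $3$-torus fibrations}, J. Differential Geom. \textbf{81} (2009), 483--573.

\bibitem{CLM} K.~Chan, N.~C. Leung, and Z.~N. Ma, \emph{Geometry of the Maurer--Cartan equation near degenerate Calabi--Yau varieties}, J. Differential Geom. \textbf{125} (2023), 1--84.

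\bibitem{En} P.~Engel, \emph{Complex structures on $S^6$}, preprint, arXiv:2609.38442.

\bibitem{FFR} S.~Felten, M.~Filip, and H.~Ruddat, \emph{Smoothing toroidal crossing spaces}, Forum Math. Pi \textbf{9} (2021), Paper No.~e7.

\bibitem{FP} S.~Felten and A.~Petracci, \emph{The logarithmic Bogomolov--Tian--Todorov theorem}, Bull. Lond. Math. Soc. \textbf{54} (2022), 1051--1066.

\bibitem{FM} R.~Friedman and R.~Miranda, \emph{Smoothing cusp singularities of small length}, Math. Ann. \textbf{263} (1983), 185--212.

\bibitem{Gr} H.~Grauert, \emph{Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume}, Invent. Math. \textbf{25} (1974), 107--142.

\bibitem{GS1} M.~Gross and B.~Siebert, \emph{Mirror symmetry via logarithmic degeneration data.~I}, J. Differential Geom. \textbf{72} (2006), 169--338.

\bibitem{GS2} M.~Gross and B.~Siebert, \emph{From real affine geometry to complex geometry}, Ann. of Math. (2) \textbf{174} (2011), 1301--1428.

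\bibitem{HS} K.~Hashimoto and T.~Sano, \emph{Examples of non-K\"ahler Calabi--Yau $3$-folds with arbitrarily large $b_2$}, Geom. Topol. \textbf{27} (2023), 131--152.

\bibitem{KK} M.~Kapovich and J.~Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. \textbf{27} (2014), 929--952.

\bibitem{KN} Y.~Kawamata and Y.~Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. \textbf{118} (1994), 395--409.

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings.~I}, Lecture Notes in Math., vol.~339, Springer, 1973.

\bibitem{KX} J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. \textbf{205} (2016), 527--557.

\bibitem{KS1} M.~Kontsevich and Y.~Soibelman, \emph{Homological mirror symmetry and torus fibrations}, Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001, pp.~203--263.

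\bibitem{KS2} M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Progr. Math., vol.~244, Birkh\"auser, 2006, pp.~321--385.

\bibitem{Ku} V.~S. Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 1008--1042.

\bibitem{Lee} N.-H. Lee, \emph{An example of non-K\"ahler Calabi--Yau fourfold}, arXiv:2102.12656.

\bibitem{LS} N.~C. Leung and M.~Symington, \emph{Almost toric symplectic four-manifolds}, J. Symplectic Geom. \textbf{8} (2010), 143--187.

\bibitem{Li1} W.~B.~R. Lickorish, \emph{A representation of orientable combinatorial $3$-manifolds}, Ann. of Math. (2) \textbf{76} (1962), 531--540.

\bibitem{Li2} W.~B.~R. Lickorish, \emph{Homeomorphisms of non-orientable two-manifolds}, Proc. Cambridge Philos. Soc. \textbf{59} (1963), 307--317.

\bibitem{Mu} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

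\bibitem{PaPe} D.~Panov and A.~Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. \textbf{22} (2012), 1814--1831.

\bibitem{PePi} U.~Persson and H.~Pinkham, \emph{Degeneration of surfaces with trivial canonical bundle}, Ann. of Math. (2) \textbf{113} (1981), 45--66.

\bibitem{Sa} T.~Sano, \emph{Examples of non-K\"ahler Calabi--Yau manifolds with arbitrarily large $b_2$}, J. Topol. \textbf{14} (2021), 1448--1460.

\bibitem{Sc} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem{Sy} M.~Symington, \emph{Four dimensions from two in symplectic topology}, Topology and geometry of manifolds (Athens, GA, 2001), Proc. Sympos. Pure Math., vol.~71, Amer. Math. Soc., 2003, pp.~153--208.

\end{thebibliography}

\end{document}
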